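\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\mA}{{\mathcal A}}
\newcommand{\mB}{{\mathcal B}}
\newcommand{\mK}{{\mathcal K}}
\newcommand{\mO}{{\mathcal O}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\WO}{W_{\mO}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Gr}{{\on{Gr}}}
\newcommand{\bGr}{\overline{\Gr}}
\newcommand{\wGr}{\widetilde{\Gr}}
\newcommand{\GL}{{\on{GL}}}
\newcommand{\IC}{{\on{IC}}}
\newcommand{\CT}{{\on{CT}}}
\newcommand{\Sat}{{\on{Sat}}}
\newcommand{\Spec}{\on{Spec}}
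\newcommand{\ad}{\on{ad}}
\newcommand{\xcoch}{\mathbb X_\bullet}
\newcommand{\xch}{\mathbb X^\bullet}

\title[Chow forms of lattices and the geometric Satake]{Chow forms of lattices and the geometric Satake equivalence in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give short proofs of Zhu's two main theorems on affine Grassmannians in mixed characteristic. Representability, in the projective form due to Bhatt and Scholze, comes from a classical resultant. The geometric Satake equivalence then comes from localizing the hyperplane class at the fixed points of a torus.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Lattices over the Witt vectors}
\subsubsection{}
Let $k$ be a perfect field of characteristic $p$. For a perfect $k$-algebra $R$, let $\Gr(R)$ be the set of finite projective $W(R)$-submodules $L\subset W(R)[1/p]^n$ with $L[1/p]=W(R)[1/p]^n$. Over $k[[t]]$, a bounded family of lattices is a family of subspaces of a fixed vector space, and Pl\"ucker coordinates put it in a projective space. Over $W(k)$ there is no such vector space. The conclusion nevertheless survives.

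\begin{thm}\label{main}
The functor $\Gr$ is an increasing union of closed subfunctors, each represented by the perfection of a projective $k$-scheme.
\end{thm}

With proper algebraic spaces in place of projective schemes, this is the first main theorem of Zhu \cite{Zhu}. His proof adds level structures and then removes them by a quotient theorem, which rests on work of Keel--Mori and on descent of flatness. The projective form is due to Bhatt and Scholze \cite{BS}. They develop $v$-descent for vector bundles, use it to construct a determinant line bundle, and prove ampleness by Keel's theorem. They point out that they have no direct construction of enough sections for an embedding.

\subsubsection{}
We write down an embedding. In Teichm\"uller coordinates, a lattice of colength $N$ in $W(k)^n$ is an irreducible cone of codimension $N$ in the affine space $(W(k)/p^N)^n$. Haboush \cite{Ha} and Kreidl \cite{Kr} used this picture to study lattices through Hilbert schemes. The trouble there is that several points can be different thickenings of one lattice. We use instead the \emph{Chow form} of the cone, which does not distinguish between these thickenings.

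On the tower of projective bundles that parametrizes lattices with a composition series, the Chow form is a resultant. It defines a map to a projective space which remembers the lattice and forgets the series. The universal lattice descends to the image because the tower can be contracted one projective line at a time. This proves Theorem \ref{main} in \S\S\ref{families}--\ref{contract}, with no algebraic spaces, $v$-descent or positivity theorems.

\subsection{The Satake equivalence}
\subsubsection{}
Now let $k$ be algebraically closed, and let $G$ be a connected reductive group over the ring of integers $\mO$ of a finite extension of $W(k)[1/p]$. Let $\Sat_G$ be the category of $L^+G$-equivariant perverse $\Ql$-sheaves on $\Gr_G$, with $\ell\neq p$, and let $\hat G$ be the dual group over $\Ql$. The second main theorem of \cite{Zhu} is the following.

\begin{thm}\label{satake}
Convolution preserves $\Sat_G$, and cohomology $H^*:\Sat_G\to\on{Vect}_{\Ql}$ is a monoidal functor. It lifts to an equivalence of monoidal categories $\Sat_G\simeq\on{Rep}(\hat G)$.
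\end{thm}

Zhu constructs a commutativity constraint and verifies its axioms through an identity of Lusztig and Yun \cite{LY}, which depends on the equivalence in equal characteristic. One can also transport the theorem from equal characteristic by comparing Hecke categories \cite{Ba,YZ2}, or prove it by fusion on diamonds \cite{FS}. The proof here uses neither fusion nor the equal characteristic theorem. It also needs no Tannakian reconstruction, decomposition theorem or hard Lefschetz theorem.

\subsubsection{}
Our plan is that of Vasserot \cite{Va}, who worked over $\mathbb C((t))$: let the Chevalley generators of $\hat G$ act on cohomology, with the $e_i$ coming from an ample class, as in Ginzburg's work \cite{Gi}. Vasserot checks the relations by reducing to minuscule and quasi-minuscule coweights and going through the groups of rank two. The new step, Lemma \ref{serre}, replaces all of this. The equivariant ample class acts by an operator $h+\sum e_i$. By localization this operator is diagonalizable away from the root hyperplanes, and that forces the Serre relations. Semisimplicity of $\Sat_G$ comes out at the end.

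The preparation for this step adapts known arguments, which we give in full: the weight functors of Mirkovi\'c and Vilonen \cite{MV}, the point count of \cite{GHKR,Hai}, and the description of equivariant cohomology and of the Chern class by Yun and Zhu \cite{YZ}. Besides the formalism of equivariant perverse sheaves and the structure theory of reductive groups, we quote Macdonald's formula, the Lang--Weil estimate and Braden's theorem. No result of \cite{Zhu} is assumed.

\subsection{Plan of the paper}
Theorem \ref{main} is proved in \S\ref{one} and Theorem \ref{satake} in \S\ref{two}. Appendix \ref{app} contains the elementary facts on perfection that we use.

\subsection{Notations}
Let $F$ be a finite totally ramified extension of $W(k)[1/p]$, with ring of integers $\mO$ and uniformizer $\varpi$. For a perfect $k$-algebra $R$ put $\WO(R)=W(R)\otimes_{W(k)}\mO$. This ring is $\varpi$-adically complete and $\varpi$-torsion free, and $\WO(R)/\varpi=R$. So an element of $\WO(R)[1/\varpi]$ is uniquely a sum $\sum_{j\gg-\infty}[x_j]\varpi^j$. We call the $x_j\in R$ its \emph{digits}. Multiplication by $[a]$ multiplies every digit by $a$.

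Schemes and $k$-algebras are perfect, except for those introduced as models. In particular $\bA^m$, $\bP^m$ and projective bundles mean their perfections. Closed subsets carry the reduced structure, and \emph{projective} means the perfection of a projective $k$-scheme. The letter $K$ denotes an arbitrary algebraically closed field over $k$.

\section{Projectivity of affine Grassmannians}\label{one}

We prove Theorem \ref{main} with $\WO$ in place of $W$, at no extra cost.

\subsection{Families of lattices}\label{families}
Write $\La_0=\WO(R)^n$, with basis $\epsilon_1,\dots,\epsilon_n$. If $L$ is a lattice, then $L/\varpi L$ is a vector bundle on $\Spec R$, and any lift of a basis of $L/\varpi L$ is a basis of $L$. So Zariski locally on $\Spec R$ we have $L=g\La_0$ with $g\in\GL_n(\WO(R)[1/\varpi])$. A finite projective $\WO(R)$-module is the same as a compatible system of vector bundles on the thickenings $\Spec\WO(R)/\varpi^h$. Hence lattices glue in the Zariski topology, and we may speak of lattices over a scheme.

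\begin{lem}\label{closed}
For lattices $L,L'$ over $S$, the conditions $L\subset L'$ and $L=L'$ are represented by closed subschemes of $S$. In particular, lattices that agree at all geometric points are equal.
\end{lem}
\begin{proof}
Locally $L=g\La_0$ and $L'=g'\La_0$. The inclusion says that the digits of negative index of the entries of $g'^{-1}g$ vanish. The last assertion holds because $S$ is reduced.
\end{proof}

In the same way, the locus where $u\in\WO(R)[1/\varpi]$ has valuation $\geq a$ is closed. If $u$ is a unit, this applies to $u^{-1}$ too, so the valuation of $u$ is locally constant. In particular the colength of a lattice $g\La_0\subset\La_0$, being the valuation of $\det g$, is locally constant.

Let $\bGr_N$ be the functor of lattices $L\subset\La_0$ of colength $N$ at every point. The closed subfunctors
\[\Gr^{(r)}=\{L\mid \varpi^r\La_0\subset L\subset\varpi^{-r}\La_0\}\]
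exhaust $\Gr$, and $L\mapsto\varpi^rL$ embeds $\Gr^{(r)}$ as a closed subfunctor of $\coprod_{N\leq 2rn}\bGr_N$. So it suffices to show that $\bGr_N$ is projective. As $\bGr_0$ is a point, we fix $N\geq1$.

\subsection{The Chow form of a lattice}\label{chow}
\subsubsection{}
Put $m=nN$, and identify $\bA^m$ with $\La_0/\varpi^N\La_0$ by
\[v(x)=\sum_{i=1}^n\sum_{j=0}^{N-1}[x_{ij}]\varpi^j\epsilon_i .\]
Then $v(ax)=[a]v(x)$. A lattice $L\in\bGr_N(K)$ contains $\varpi^N\La_0$, so it is determined by the cone
\[C_L=\{x\in K^m\mid v(x)\in L\}.\]
If $L$ has the basis $(\varpi^{a_i}\epsilon_i)$, then $C_L$ is the coordinate subspace given by $x_{ij}=0$ for $j<a_i$. Every $L$ is a translate of such a lattice under $\GL_n(\WO(K))$, which acts on $\bA^m_K$ by automorphisms. So $C_L$ is always closed and irreducible of codimension $N$. Let
\[H_L=\{A\in\on{Mat}_{m\times N}(K)\mid At\in C_L\text{ for some }0\neq t\in K^N\}.\]

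\begin{lem}\label{hyper}
The set $H_L$ is an irreducible proper subset of $\on{Mat}_{m\times N}(K)$, and it determines $L$.
\end{lem}
\begin{proof}
It is the image of $C_L\times\on{Mat}_{m\times(N-1)}\times\GL_N$ under $(x,A',g)\mapsto(x|A')g$, hence irreducible. If $x\in C_L$, every matrix with first column $x$ lies in $H_L$. If $x\notin C_L$, a general $N$-dimensional subspace through $x$ meets $C_L$ only in $0$, since $C_L$ is a closed cone of codimension $N$. So some matrix with first column $x$ lies outside $H_L$.
\end{proof}

\subsubsection{}
We use the Demazure tower of \cite[\S1.3]{Zhu}. Let $\wGr_0=\Spec k$ and $L_0=\La_0$. Given $\wGr_j$ with a lattice $L_j$, let $\wGr_{j+1}\to\wGr_j$ be the bundle of line quotients of $L_j/\varpi L_j$, and let $L_{j+1}$ be the kernel of the map from $L_j$ to the universal quotient. It is a lattice: locally it has the basis $\varpi b_1,b_2,\dots,b_n$ for a suitable basis $(b_i)$ of $L_j$. Each $\wGr_j$ is projective (\S\ref{models}). Its $K$-points are the chains $\La_0=L_0\supset\dots\supset L_j$ with quotients of length one.

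Recall the resultant of $N$ forms of degree $q$ in $N$ variables \cite[IX, \S3]{La}. It is a polynomial over $\bZ$ in their coefficients, homogeneous of degree $q^{N-1}$ in those of each form. Over $K$ it vanishes exactly when the forms have a common nonzero root.

\begin{prop}\label{phi}
There is a morphism $\phi$ from $\wGr_N$ to a projective space $\bP$ such that two $K$-points have the same image if and only if they have the same lattice $L_N$.
\end{prop}
\begin{proof}
Cover $\wGr_N$ by finitely many affine opens $\Spec R$ on which each line bundle $L_{j-1}/L_j$ is generated by an element $w_j\in L_{j-1}$. Over any $R$-algebra, an element of $\La_0$ is congruent modulo $L_N$ to exactly one sum $\sum_j[y_j]w_j$. Indeed, its class modulo $L_1$ gives $y_1$; after subtracting $[y_1]w_1$, its class modulo $L_2$ gives $y_2$; and so on. Applied to $v(x)$, this defines $f_1,\dots,f_N\in R[x_{ij}^{1/p^\infty}]$ with
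\[v(x)\equiv[f_1(x)]w_1+\dots+[f_N(x)]w_N\pmod{L_N}.\]
By uniqueness, $f_j(ax)=af_j(x)$ for an indeterminate $a$. So for a large power $q$ of $p$, which we take the same on all charts, the $f_j^q$ are ordinary forms of degree $q$. For an $m\times N$ matrix $A$ of indeterminates, put
\begin{equation}\label{res}
\Phi(A)=\on{Res}_t\big(f_1(At)^q,\dots,f_N(At)^q\big)\in R[A].
\end{equation}
This is a form of degree $Nq^N$.

At a $K$-point with last lattice $L$, the $f_j$ cut out $C_L$, so the zero set of $\Phi$ is $H_L$. By Lemma \ref{hyper}, $\Phi$ is there a nonzero constant times a power of the irreducible equation of $H_L$. The exponent is fixed by the degree. Therefore the line $K\Phi$ depends only on $L$, and it determines $L$.

Let $\bP$ be the space of lines of forms of degree $Nq^N$ in $A$. The coefficients of $\Phi$ have no common zero, so they define a map $\Spec R\to\bP$. On overlaps these maps agree at geometric points. They glue because $\wGr_N$ is reduced.
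\end{proof}

\subsection{Contracting the tower}\label{contract}
\subsubsection{}
The next statement is an easy case, adapted to lattices, of the fibral descent criterion \cite[Theorem 1.3]{BS}. We prove it directly. The argument for fibers of dimension one is familiar from the theory of rational surface singularities.

\begin{prop}\label{descent}
Let $Y$ be the perfection of a $k$-scheme of finite type, and let $Z$ be a closed subscheme of a $\bP^r$-bundle over $Y$. Let $L$ be a lattice over $Z$. Suppose that for every $y\in Y(K)$ the fiber $Z_y$ is a nonempty linear subspace, and that $L$ takes the same value at all points of $Z_y(K)$. Then $L$ is the pullback of a unique lattice over $Y$.
\end{prop}
\begin{proof}
Uniqueness follows from Lemma \ref{closed}. So we may assume $Y=\Spec R$ and $Z\subset\bP^r_R$, and may shrink $Y$ around a given closed point $y$. For $r=0$ we have $Z=Y$.

\emph{The case $r=1$.} Choose a finite type model $Y_0$ of $Y$, and let $Z_0\subset\bP^1_{Y_0}$ be the reduced model of $Z$. Since $\bP^1$ is covered by two affines, $H^1$ is right exact on quasi-coherent sheaves on it and on its closed subschemes. In particular $H^1(Z,\mO_Z)=0$. Also $H^0(Z,\mO_Z)=R$: the fibers are connected and nonempty, so the finite part of the Stein factorization of $Z_0\to Y_0$ is bijective on $K$-points, and Lemma \ref{homeo} applies.

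We claim that $E=L/\varpi L$ is trivial after shrinking $Y$. Frobenius is an automorphism of $Z$, so for this claim we may replace $E$ by a Frobenius pullback. We may thus assume that it comes from a vector bundle $E_0$ on $Z_0$. The scheme $Z_{0,y}$ is either finite or the whole line, and in both cases $E_0$ is trivial on it. In the second case this is because $E_0|_{Z_{0,y}}=\bigoplus\mO(a_i)$ becomes trivial on the perfect geometric fiber, where $L$ is constant. So $H^1(Z_{0,y},E_0)=0$.

By right exactness and Nakayama's lemma, $H^1(Z_0,E_0)=0$ after shrinking. The sheaf $\mathfrak m_yE_0$ is a quotient of a finite sum of copies of $E_0$, so $H^1(Z_0,\mathfrak m_yE_0)=0$ as well. Hence a basis of $E_0$ on the fiber lifts to $Z_0$. By properness it is a basis over a neighborhood of $y$. This proves the claim.

Now $H^1(Z,E)=0$. Using the sequences $0\to E\to L/\varpi^{h+1}\to L/\varpi^h\to0$, we lift a basis of $E$ to a global basis of $L$. So $L=g\La_0$, where the digits of the entries of $g^{\pm1}$ lie in $H^0(Z,\mO_Z)=R$. Thus $L$ comes from $Y$.

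\emph{The case $r>1$.} Fix a coordinate point $o\in\bP^r$, and view $\bP^{r-1}$ as the space of lines $l$ through $o$. Let
\[Z'=\{(y,l,z)\mid z\in l\cap Z_y\},\]
and let $Z''$ be its image in $Y\times\bP^{r-1}$, a closed subset. Then $Z'$ is closed in a $\bP^1$-bundle over $Z''$, with nonempty linear fibers $l\cap Z_y$. The fiber $Z''_y$ is also linear: it is $\bP^{r-1}$ if $o\in Z_y$, and the projection of $Z_y$ from $o$ otherwise. So the pullback of $L$ to $Z'$ descends to $Z''$ by the case $r=1$, and then to $Y$ by induction. Since $Z'\to Z$ is surjective, the result pulls back to $L$ by Lemma \ref{closed}.
\end{proof}

\subsubsection{}
We can now identify $\bGr_N$ with the image of $\phi$.

\begin{proof}[Proof of Theorem \ref{main}]
For $0\leq j\leq N$, let $Y_j$ be the image of $(\on{pr},\phi):\wGr_N\to\wGr_j\times\bP$. It is closed, hence projective, and $Y_N=\wGr_N$. By Proposition \ref{phi} and the existence of composition series, a $K$-point of $Y_j$ is a chain $L_0\supset\dots\supset L_j$ together with a lattice $L\in\bGr_N(K)$ contained in $L_j$.

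For $j<N$, the scheme $Y_{j+1}$ is closed in the projective bundle $\wGr_{j+1}\times_{\wGr_j}Y_j$. Its fiber over the point above consists of the line quotients of the nonzero vector space $L_j/(L+\varpi L_j)$. So Proposition \ref{descent} descends the lattice $L_N$ along
\[Y_N\to Y_{N-1}\to\dots\to Y_0\subset\bP.\]
We obtain a map $Y_0\to\bGr_N$ which is bijective on $K$-points.

Let $\Spec R\to\bGr_N$ be any map. By Lemma \ref{closed}, the fiber product $\Spec R\times_{\bGr_N}Y_0$ is a closed subscheme of $\Spec R\times Y_0$. Its projection to $\Spec R$ is universally closed and bijective on $K$-points, so it is an isomorphism by Lemma \ref{homeo}. Hence $Y_0\simeq\bGr_N$.
\end{proof}

\subsection{Torus weights and general groups}
The diagonal torus of $\GL_n$ over $k$ acts on $\bGr_N$ through Teichm\"uller lifts.

\begin{lem}\label{weight}
The embedding $\bGr_N\subset\bP$ is equivariant for a linear action of this torus. At the lattice with basis $(\varpi^{a_i}\epsilon_i)$, the fiber of $\mO(1)$ has the character $\prod t_i^{q^Na_i}$.
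\end{lem}
\begin{proof}
The torus acts on $\bA^m$ by $x_{ij}\mapsto t_ix_{ij}$, and $H_{tL}=tH_L$. So we let it act on forms by $(t\Phi)(A)=\Phi(t^{-1}A)$. At the given lattice, $\Phi$ is proportional to the $q^N$-th power of the minor of $A$ on the rows $(i,j)$ with $j<a_i$.
\end{proof}

For a smooth affine group scheme $G$ over $\mO$, put $L^+G(R)=G(\WO(R))$ and $LG(R)=G(\WO(R)[1/\varpi])$. Let $\Gr_G(R)$ be the set of $G$-torsors over $\WO(R)$ trivialized over $\WO(R)[1/\varpi]$. By Hensel's lemma, $\Gr_G$ is the \'etale quotient $LG/L^+G$. There is a closed embedding $G\subset\GL_n$ with $Q=\GL_n/G$ quasi-affine \cite[\S1.b]{PR}, and with $Q$ affine if $G$ is reductive \cite[Corollary 9.7.7]{Al}. The usual argument now applies.

\begin{cor}\label{general}
The map $\Gr_G\to\Gr$ is a locally closed embedding, and a closed embedding if $G$ is reductive.
\end{cor}
\begin{proof}
A lift of $g\La_0$ to $\Gr_G(R)$ is an extension of $g^{-1}G\in Q(\WO(R)[1/\varpi])$ to a $\WO(R)$-point. Let $Q$ be open in an affine scheme $\bar Q$. Extending to $\bar Q$ is the closed condition that certain digits vanish. The extension lands in $Q$ if and only if its reduction modulo $\varpi$ does, which is an open condition.
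\end{proof}

\section{The Satake equivalence}\label{two}

From now on $k$ is algebraically closed and $G$ is connected reductive over $\mO$, hence split. We write $\Gr$ for $\Gr_G$, describe subsets by their $k$-points, and ignore Tate twists. Fix a split maximal torus and a Borel subgroup $T\subset B=TU$, with weights $\xch$, coweights $\xcoch$, simple roots $\al_i$ and Weyl group $\mathsf W$. We write $\nu\leq\la$ if $\la-\nu$ is a sum of positive coroots, and $d_\la=\langle2\rho,\la\rangle$. For $\mu$ dominant, $V_\mu$ is the simple $\hat G$-module of highest weight $\mu$, with weight spaces $V_\mu(\la)$. The special fiber of $T$, also written $T$, acts on $\Gr$ through Teichm\"uller lifts.

\subsection{The category and the ample class}
\subsubsection{}
By the Cartan decomposition, the $L^+G$-orbits in $\Gr$ are the $\Gr_\mu=G(\mO)\varpi^\mu$ with $\mu$ dominant. The stabilizer of $\varpi^\mu$ is generated by $T(\mO)$ and the groups $U_\al(\varpi^{\max(0,\langle\al,\mu\rangle)}\mO)$, so it is connected of codimension $d_\mu$. Thus $\dim\Gr_\mu=d_\mu$, and equivariant local systems on $\Gr_\mu$ are constant.

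A \emph{complex} will be an $L^+G$-equivariant constructible complex supported on some $X=\Gr\cap\Gr^{(r)}$. Such an $X$ is projective and is a finite union of orbits. Subsets of $\Gr$ are tacitly intersected with a large $X$. The perverse complexes form $\Sat_G$, whose simple objects are the intersection complexes $\IC_\mu$ of the orbit closures.

Let $\Gr\tilde\times\Gr=LG\times^{L^+G}\Gr$. It has a projection $p_1$ to $\Gr$, a projection $p_2$ to the stack $L^+G\backslash\Gr$, and the action map $m$ to $\Gr$. Convolution is defined by
\[\mA\star\mB=m_!(\mA\tilde\boxtimes\mB),\qquad \mA\tilde\boxtimes\mB=p_1^*\mA\otimes p_2^*\mB.\]
As $(p_1,m)$ is an isomorphism onto $\Gr\times\Gr$, all supports are projective. So convolution commutes with Verdier duality $\mathbb D$.

\subsubsection{}
Choose $G\subset\GL_n$ so that $T$ is diagonal, with weights $\chi_1,\dots,\chi_n$. Put
\[\kappa:\xcoch\to\xch,\qquad\kappa(\la)=\sum_i\langle\chi_i,\la\rangle\chi_i.\]
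This is a $\mathsf W$-invariant positive definite form. So $\kappa$ is injective, and $\kappa(\al^\vee)$ is a positive multiple of $\al$ for every root $\al$.

By Lemma \ref{weight}, each connected component of $X$ embeds in a projective space with a linear $T$-action, in such a way that $\mO(1)$ has weight $q^N(\kappa(\la)+\chi)$ at $\varpi^\la$. Here $\chi$ is a fixed multiple of $\sum\chi_i$, due to the translation by a power of $\varpi$. Taking $q^{-N}c_1^T(\mO(1))-\chi$ on each component gives a class
\begin{equation}\label{class}
c\in H^2_T(X),\qquad c|_{\varpi^\la}=\kappa(\la).
\end{equation}
Its image in $H^2(X)$ is the class of an ample $\mathbb Q$-line bundle.

\subsection{Weight functors}
\subsubsection{}
A cocharacter $\eta$ of $T$ determines a Levi subgroup $M_\eta$, its centralizer, and a unipotent group $U_\eta$, whose roots are those positive on $\eta$. By the Iwasawa decomposition, every point of $\Gr$ is $ux$ with $u\in U_\eta(F)$ and $x\in\Gr_{M_\eta}$. Writing $u$ as a product of root elements, we see that
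\begin{equation}\label{limit}
\lim_{t\to0}\eta(t)ux=x.
\end{equation}
In particular, the fixed points of a regular $\eta$ are the $\varpi^\la$, $\la\in\xcoch$. If $\eta$ is also dominant, the attractor of $\varpi^\la$ is $S_\la=U(F)\varpi^\la$, and its repeller is $w_0S_{w_0\la}$, where $w_0\in\mathsf W$ is the longest element.

\begin{lem}\label{closure}
The set $\bigcup_{\nu\leq\la}S_\nu$ is closed.
\end{lem}
\begin{proof}
First, the class of $\la$ modulo the coroot lattice is a locally constant function on $\Gr=\bigsqcup S_\la$. If the derived group of $G$ is simply connected, this class is read off from the valuations of $\chi(g)$ for the characters $\chi$ of $G$, and these are locally constant. In general, $G$ is the quotient of such a group $G'$ by a central torus, and $X$ lies in the image of some $X'\subset\Gr_{G'}$. By properness, each of the finitely many level sets in $X$ is closed, hence also open.

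Now suppose that $S_\nu$ meets the closure of $S_\la$. For a linear action of $\mathbb G_m$ on a projective space, the set of points at whose limit $\mO(1)$ has weight $\leq a$ is a linear subspace. Hence $\langle\kappa(\la-\nu),\eta\rangle\geq0$ for every regular dominant $\eta$. As $\la-\nu$ lies in the coroot lattice, $\nu\leq\la$.
\end{proof}

The following proof is taken from \cite{GHKR,Hai}. Zhu argues similarly.

\begin{lem}\label{count}
We have $\dim(S_\la\cap\Gr_\mu)\leq\langle\rho,\la+\mu\rangle$, and exactly $\dim V_\mu(\la)$ irreducible components have that dimension.
\end{lem}
\begin{proof}
Suppose first that $\mO$ comes from a local field with residue field $\bF_q$. Macdonald's formula \cite[Theorem 5.6.1]{HKP} for the Satake transform of a double coset reads
\[\sum_\la\frac{\#(S_\la\cap\Gr_\mu)(\bF_q)}{q^{\langle\rho,\la+\mu\rangle}}\,e^\la=\frac1{\mathsf W_\mu(q^{-1})}\sum_{w\in\mathsf W}w\Big(e^\mu\prod_{\al>0}\frac{1-q^{-1}e^{-\al^\vee}}{1-e^{-\al^\vee}}\Big).\]
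Here $\mathsf W_\mu(t)$ is the Poincar\'e polynomial of the stabilizer of $\mu$. As $q\to\infty$ through unramified extensions, the right side tends to Weyl's formula for the character of $V_\mu$. The Lang--Weil estimate gives the result.

In general, write $\mO=W(k)[x]/(E)$ with $E$ Eisenstein. By Krasner's lemma we may assume that the coefficients of $E$ have finitely many nonzero digits. Then $E$ is Eisenstein over $W(k')$, where $k'\subset k$ is the perfection of a finitely generated $\bF_p$-algebra. Section \ref{one} works unchanged over $k'$, with $W(R)[x]/(E)$ for $\WO(R)$, as it only needs the base to be the perfection of a noetherian ring. Orbits and attractors are constructible, so $S_\la\cap\Gr_\mu$ is a geometric generic fiber of a constructible family over $\Spec k'$. The dimension and the number of top-dimensional geometric components are constant over a dense open subset. That subset contains a point with finite residue field.
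\end{proof}

Put $\CT_\la(\mA)=H_c^{d_\la}(S_\la,\mA)$ and $\CT=\bigoplus_\la\CT_\la$. Let $\Delta_\mu={}^pH^0(j_!\Ql[d_\mu])$, where $j$ is the inclusion of $\Gr_\mu$.

\begin{prop}\label{MV}
\begin{enumerate}
\item For every complex $\mK$ we have $H_c^{d_\la+i}(S_\la,\mK)=\CT_\la({}^pH^i\mK)$.
\item $\dim\CT_\la(\Delta_\mu)=\dim V_\mu(\la)$.
\item The functor $\CT$ is exact and faithful on $\Sat_G$.
\item Convolution preserves $\Sat_G$.
\end{enumerate}
\end{prop}
\begin{proof}
Stratifying $S_\la$ by the $\Gr_\mu$ and using Lemma \ref{count}, we get the following estimate. If $\mK\in D^b_c(S_\la)$ has stalks in degrees $\leq-d_\mu$ along each $\Gr_\mu$, then
\begin{equation}\label{bound}
H^i_c(S_\la,\mK)=0\quad\text{for }i>d_\la.
\end{equation}
This applies to $\mA\in\Sat_G$. Braden's theorem \cite{Br} says that, for a $\mathbb G_m$-equivariant complex on a normal variety, the $!$-pushforward to the fixed locus of its $*$-restriction to the attractor agrees with the $*$-pushforward of its $!$-restriction to the repeller. Applied in the ambient projective space, it shows that $H^i_c(S_\la,\mA)$ is dual to $H_c^{-i}(w_0S_{w_0\la},\mathbb D\mA)$. By \eqref{bound} this vanishes for $i<d_\la$. So only the degree $d_\la$ survives. This gives the exactness of $\CT_\la$ and, by perverse truncation, (1).

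By (1), $\CT_\la(\Delta_\mu)=H_c^{d_\la+d_\mu}(S_\la\cap\Gr_\mu)$, which gives (2). The kernel of $\Delta_\mu\twoheadrightarrow\IC_\mu$ has constituents $\IC_\nu$ with $d_\nu<d_\mu$. These are quotients of $\Delta_\nu$, so $\CT_\mu$ kills them by (2). Hence $\CT_\mu(\IC_\mu)\neq0$, which gives (3).

For (4), restrict $\mA\tilde\boxtimes\mB$ to $m^{-1}(S_\tau)$ and apply $p_{1!}$. The fiber over $x=u\varpi^\la\in S_\la$ is $S_{\tau-\la}$, so the stalk at $x$ is $\mA_x\otimes\CT_{\tau-\la}(\mB)[-d_{\tau-\la}]$. Applying \eqref{bound} on each $S_\la$ gives $H^i_c(S_\tau,\mA\star\mB)=0$ for $i>d_\tau$. By (1) and (3), ${}^pH^i(\mA\star\mB)=0$ for $i>0$. Duality gives the same for $i<0$.
\end{proof}

\subsection{Equivariant cohomology and the monoidal structure}
\subsubsection{}
Let $R_T=H_T^*(\on{pt})=\on{Sym}(\xch\otimes\Ql)$. For $\mA\in\Sat_G$ put $\bH(\mA)=H_T^*(\Gr,\mA)$.

We use the localization theorem in the following form: for a $T$-stable locally closed $S\subset X$, the restriction $H^*_{T,c}(S,\mA)\to H^*_T(S^T,\mA)$ becomes an isomorphism once the \emph{roots} are inverted. To see that the roots suffice, cut $S\setminus S^T$ into finitely many locally closed pieces on which the connected stabilizer $T'$ is constant. By \eqref{limit}, $T'$ has no regular cocharacter, so some root is trivial on it. That root is nilpotent on the piece, since the $T/T'$-equivariant cohomology of the piece is bounded.

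For $x\in\bH(\mA)$, let $x_\nu$ be its restriction to $\varpi^\nu$, with scalars extended to the fraction field of $R_T$. The next splitting is that of \cite[Lemma 2.2]{YZ}.

\begin{lem}\label{split}
There are natural identifications
\[\CT_\la(\mA)=\{x\in\bH^{d_\la}(\mA)\mid x_\nu=0\text{ unless }\nu\geq\la\},\qquad\bH(\mA)=R_T\otimes\CT(\mA).\]
In particular $H^*(\Gr,\mA)=\CT(\mA)$. There are natural maps $e_i:\CT_\la\to\CT_{\la+\al_i^\vee}$ such that
\begin{equation}\label{chern}
cx=\kappa(\la)x+\sum_ie_ix\qquad\text{for }x\in\CT_\la(\mA).
\end{equation}
\end{lem}
\begin{proof}
Let $I\subset\xcoch$ be stable under adding positive coroots. By Lemma \ref{closure}, $S_I=\bigcup_{\nu\in I}S_\nu$ is open. Put $\bH_I=H^*_{T,c}(S_I,\mA)$. Only the finitely many $\nu$ with $\varpi^\nu\in X$ matter here.

Since $H_c^*(S_\la,\mA)$ lies in one degree, $H^*_{T,c}(S_\la,\mA)=R_T\otimes\CT_\la(\mA)$. For $\la$ minimal in $I$, the connecting map from this module to $\bH_{I\setminus\la}$ vanishes after localization. By induction $\bH_{I\setminus\la}$ is free, so the map is zero, and we get an exact sequence
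\begin{equation}\label{exact}
0\to\bH_{I\setminus\la}\to\bH_I\to R_T\otimes\CT_\la(\mA)\to0.
\end{equation}
Thus $\bH_I$ is a free submodule of $\bH(\mA)$ with free quotient. By localization, it consists of the $x$ with $x_\nu=0$ for all $\nu\notin I$.

By \eqref{exact}, $\bH_{>\la}$ lies in degrees $\geq d_\la+2$. So the part of degree $d_\la$ of $\bH_{\geq\la}$ maps isomorphically to $\CT_\la(\mA)$. This is the first identification. It splits \eqref{exact}, whence $\bH_I=\bigoplus_{\nu\in I}R_T\otimes\CT_\nu(\mA)$. As $\bH(\mA)$ is free, ordinary cohomology is $\bH(\mA)\otimes_{R_T}\Ql$.

Finally, $(cx)_\nu=\kappa(\nu)x_\nu$ by \eqref{class}. So the action of $c$ does not depend on $X$. For $x\in\CT_\la(\mA)$, the element $cx-\kappa(\la)x$ lies in the part of degree $d_\la+2$ of $\bH_{>\la}$, which is $\bigoplus_i\CT_{\la+\al_i^\vee}(\mA)$.
\end{proof}

\subsubsection{}
Lemma \ref{split} describes the grading and the $e_i$ in terms of fixed points, so they are easy to follow under convolution.

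\begin{prop}\label{monoidal}
The functor $H^*=\CT$ has a monoidal structure which respects the $\xcoch$-grading, and under which $e_i$ acts on $\CT(\mA)\otimes\CT(\mB)$ as $e_i\otimes1+1\otimes e_i$.
\end{prop}
\begin{proof}
The fixed points of $\Gr\tilde\times\Gr\simeq\Gr\times\Gr$ are the classes $[\varpi^\la,\varpi^\nu]$. The stalk of $\mA\tilde\boxtimes\mB$ at such a point is $\mA_{\varpi^\la}\otimes\mB_{\varpi^\nu}$, and this is $T$-equivariant because $T$ commutes with $\varpi^\la$. So localization identifies the free modules $\bH(\mA\star\mB)$ and $\bH(\mA)\otimes_{R_T}\bH(\mB)$ over the fraction field of $R_T$. For $x\in\bH(\mA)$ and $b\in H^*_{L^+G}(\Gr,\mB)$, it matches
\begin{equation}\label{cup}
p_1^*x\cup p_2^*b\quad\text{with}\quad x\otimes b.
\end{equation}
By Leray--Hirsch for $G/T$, the classes $b$ generate $\bH(\mB)$ over $R_T$. So they span $H^*(\Gr,\mB)$, and by Leray--Hirsch for $p_1$ the left sides of \eqref{cup} span $\bH(\mA\star\mB)$. Therefore the identification restricts to an isomorphism
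\[\bH(\mA)\otimes_{R_T}\bH(\mB)\simeq\bH(\mA\star\mB).\]
It is natural, unital and associative, since the identification of stalks is.

The map $m$ sends $[\varpi^\la,\varpi^\nu]$ to $\varpi^{\la+\nu}$. So by Lemma \ref{split}, the isomorphism carries $\CT_\la(\mA)\otimes\CT_\nu(\mB)$ into $\CT_{\la+\nu}(\mA\star\mB)$. Since $\kappa$ is additive, it carries $c\otimes1+1\otimes c$ to $c$. Now use \eqref{chern}.
\end{proof}

By \eqref{cup}, this monoidal structure on $H^*$ is given by cup products of equivariant classes. So it is the one defined in \cite[\S2.3]{Zhu}.

\subsection{The Chevalley--Serre relations}
Fix $\mA\in\Sat_G$, and write $V=\CT(\mA)$ and $V(\la)=\CT_\la(\mA)$.

\begin{lem}\label{serre}
Let $i\neq j$ and $a=-\langle\al_i,\al_j^\vee\rangle$. Then $(\ad e_i)^{a+1}e_j=0$ on $V$.
\end{lem}
\begin{proof}
The coweight $\beta=\al_j^\vee+(a+1)\al_i^\vee$ is not proportional to a coroot, because $s_i\beta=\al_j^\vee-\al_i^\vee$ is not. So there is a point $\xi\in\xcoch\otimes\Ql$ at which $\kappa(\beta)$ vanishes and no root does. Scale it so that $\langle\kappa(\al_i^\vee),\xi\rangle=1$.

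Specialize $\bH(\mA)=R_T\otimes V$ at $\xi$. By \eqref{chern}, $c$ becomes $h+\sum_re_r$, where $h$ acts on $V(\la)$ by $\langle\kappa(\la),\xi\rangle$. This operator is diagonalizable. Indeed, no root vanishes at $\xi$, so localization splits $V$ into the contributions of the fixed points, and $c$ is a scalar on each.

We have $[h,e_i]=e_i$ and $[h,e_j]=-(a+1)e_j$. Conjugation by $\exp(e_i)$ takes $h+e_i$ to $h$, so
\[h+\sum_{r\neq i}\exp(\ad e_i)e_r\]
is diagonalizable too. Fix $\la$, and let $V'$ and $V''$ be the sums of the weight spaces over $\la+\bZ\al_i^\vee$ and $\la+\al_j^\vee+\bZ\al_i^\vee$. Then $V'\oplus V''$ is a subquotient of $V$ for this operator, which acts on it as
\[h+\sum_{s\geq0}n_s,\qquad n_s=\frac{(\ad e_i)^se_j}{s!}:V'\to V''.\]
Here $[h,n_s]=(s-a-1)n_s$, and all products $n_sn_{s'}$ vanish. Conjugation by $1+\sum_{s\neq a+1}n_s/(s-a-1)$ therefore leaves $h+n_{a+1}$. The two terms commute, $h$ is diagonalizable and $n_{a+1}$ is nilpotent. As the sum is diagonalizable, $n_{a+1}=0$.
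\end{proof}

\begin{lem}\label{lefschetz}
If $s=-\langle\al_i,\la\rangle\geq0$, then $e_i^s:V(\la)\to V(\la+s\al_i^\vee)$ is bijective.
\end{lem}
\begin{proof}
Suppose first that $G$ has semisimple rank one. We show that $c^s:H^{-s}(\Gr,\mA)\to H^s(\Gr,\mA)$ is bijective for all $s\geq0$. Each $H^s$ is exact on $\Sat_G$, so we may take $\mA=\IC_\mu$. Let $Y$ be its support and $d=d_\mu$. By Proposition \ref{MV},
\[\dim H^*(Y,\IC_\mu)\leq\dim V_\mu=d+1.\]
The canonical map $\Ql[d]\to\IC_\mu$ on $Y$ is bijective on top cohomology, both sides being $H^{2d}_c(\Gr_\mu)$. By ampleness $c^d\neq0$ in $H^{2d}(Y)$. So the images of $1,c,\dots,c^d$ are nonzero and form a basis of $H^*(Y,\IC_\mu)$. This proves the assertion.

In general we pass to a Levi subgroup, as in \cite{Va}. Choose a dominant $\eta$ orthogonal to $\al_i$ and to no other simple root. Let $M=M_\eta$ and $J=\la+\bZ\al_i^\vee$. By Lemma \ref{closure} for $G$ and for $M$, the set $S_J=\bigcup_{\nu\in J}S_\nu$ is locally closed, and $Z=S_J\cap\Gr_M$ is open and closed in $\Gr_M$. Let $\pi:S_J\to Z$ be the limit map \eqref{limit}. The number $\langle\kappa(\nu),\eta\rangle$ is constant on $J$, so on each component of $X$ the map $\pi$ is the linear projection to one weight space of $\eta$. Hence $\pi$ is a morphism and $\pi^*\mO(1)=\mO(1)$. It is $L^+M$-equivariant, and the preimage of the semi-infinite orbit $S_\nu^M\subset Z$ is $S_\nu$.

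The number $\delta=d_\nu-\langle\al_i,\nu\rangle$ is also constant on $J$. Put $\mK=\pi_!(\mA|_{S_J})[\delta]$. Then $H^*_c(S^M_\nu,\mK)$ is $V(\nu)$, placed in degree $\langle\al_i,\nu\rangle$. By Proposition \ref{MV} for $M$, the complex $\mK$ is perverse. By \eqref{exact} and \eqref{chern}, the ample class acts on
\[H^*(Z,\mK)=H_c^{*+\delta}(S_J,\mA)=\bigoplus_{\nu\in J}V(\nu)\]
as $e_i$. So the rank one case finishes the proof.
\end{proof}

\subsection{The action of the dual group}
\subsubsection{}
Let $h_i$ act on $V(\la)$ by $\langle\al_i,\la\rangle$. By Lemma \ref{lefschetz}, applied on each string $\la+\bZ\al_i^\vee$, there is an operator $f_i$ of weight $-\al_i^\vee$ such that $(e_i,h_i,f_i)$ is an $\mathfrak{sl}_2$-triple. Consider its adjoint action on $\on{End}(V)$, and let $j$ and $a$ be as in Lemma \ref{serre}. The vector $e_j$ has weight $-a$ and is killed by $(\ad e_i)^{a+1}$. So it is a lowest weight vector, that is, $[f_i,e_j]=0$. Exchanging $i$ and $j$, we see that $f_j$ is a highest weight vector of weight $a$. So $(\ad f_i)^{a+1}f_j=0$.

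These are all the relations in Serre's presentation \cite[VI]{Se}. Together with the grading by $\xcoch=\xch(\hat T)$, they make $V$ a representation of $\hat G$. A graded linear map that commutes with the $e_i$ is equivariant for a Borel subgroup of $\hat G$, hence for $\hat G$. This applies to the maps induced by morphisms in $\Sat_G$, and to the isomorphism of Proposition \ref{monoidal}. We have thus lifted $H^*$ to an exact faithful monoidal functor
\[\CT:\Sat_G\to\on{Rep}(\hat G).\]

\subsubsection{}
It remains to see that this functor is an equivalence.

\begin{proof}[Proof of Theorem \ref{satake}]
By Proposition \ref{MV}(2), $\CT(\Delta_\mu)$ has the character of $V_\mu$, so it is isomorphic to $V_\mu$. Since $\CT$ is exact and faithful, $\Delta_\mu$ is simple. Thus $\Delta_\mu=\IC_\mu$.

Consider an extension $0\to\IC_\nu\to\mA\to\IC_\mu\to0$ in $\Sat_G$. After dualizing, we may assume $d_\nu\leq d_\mu$. Then $\Gr_\mu$ is open in the support of $\mA$. The extension splits over $\Gr_\mu$, where equivariant local systems are constant. By adjunction the splitting extends to a map $\IC_\mu=\Delta_\mu\to\mA$, which splits the extension. So $\Sat_G$ is semisimple. As $\CT$ matches its simple objects with those of $\on{Rep}(\hat G)$, it is an equivalence.
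\end{proof}

\appendix
\section{Facts on perfect schemes}\label{app}

\subsection{Models}\label{models}
Let $X$ be the perfection of a noetherian scheme $X_0$, called a model of $X$. The two have the same topological space, geometric points and \'etale site. So statements about constructible sheaves on $X$ are statements about $X_0$. The ring $H^0(X,\mO_X)$ is the perfection of $H^0(X_0,\mO_{X_0})$.

If $E$ is a vector bundle on $X$, raising its transition functions to a large power of $p$ shows that some Frobenius pullback of $E$ comes from $X_0$. The relative Frobenius identifies the perfect projective bundles of $E$ and of this pullback. So a projective bundle over a projective scheme is projective.

\subsection{Universal homeomorphisms}
The following is well known; see \cite[Lemma 3.8]{BS}.

\begin{lem}\label{homeo}
A universally closed morphism of perfect schemes which is bijective on $K$-points for all $K$ is an isomorphism.
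\end{lem}
\begin{proof}
It is a universal homeomorphism, hence integral \cite[Tag 04DF]{St}. So locally it is an integral extension $R\subset R'$ of perfect rings. Let $b\in R'$, and let $I_r$ be the annihilator of the finite $R$-module $R[b^{p^r}]/R$. These ideals increase. If one of them is $R$, then $b\in R$ by perfectness.

Otherwise, localize at a minimal prime $\mathfrak m$ over $\bigcup I_r$. Then $R'$ is local with the same residue field as $R$. After subtracting an element of $R$ from $b$, we can write $b^{p^s}=\sum a_ib_i$ with $a_i\in\mathfrak m$ and $b_i\in R[b]$. For large $r$ all the $a_i^{p^r}$ lie in $I_r$, so $b^{p^{r+s}}\in I_rR[b^{p^r}]\subset R$. This contradicts $I_{r+s}\subset\mathfrak m$.
\end{proof}

\end{document}
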